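\documentclass[a4paper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}
\newcommand{\rP}{\mathrm{P}}
\newcommand{\rE}{\mathrm{E}}
\newcommand{\rQ}{\mathrm{Q}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\sh}{\mathsf{s}}

\begin{document}

\title{No strong solutions for heat equations with Wright--Fisher\\ and interactive branching noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The density of a randomly reproducing population on the line solves a stochastic heat equation whose noise coefficient vanishes like a square root. We show that near the edge of the occupied region such a density is not determined by the driving white noise. The branching rate may be any positive continuous adapted field, and the drift any locally bounded predictable field. In particular, strong existence and pathwise uniqueness fail for the Wright--Fisher and stochastic Fisher--KPP equations, from every nontrivial continuous initial state. They also fail for mutually catalytic branching.
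\end{abstract}

\tableofcontents

\section{Introduction}

The simplest model of a population spread over the line rests on two assumptions:
\begin{description}
\item[] (A) individuals move as Brownian particles and reproduce independently,
\item[] (B) reproduction is critical and has constant variance.
\end{description}
In the high density limit, the total size is the continuous state branching process $d\xi=\sqrt\xi\,dB$. The spatial density solves
\begin{equation}\label{sbm}
\partial_tu=\tfrac12u''+\sqrt u\,\dot W,
\end{equation}
where $W$ is a space-time white noise, see \cite{KS}, \cite{Re}. A solution is called \emph{strong} if it is a measurable function of the driving noise. \emph{Pathwise uniqueness} means that two solutions on the same filtered space, with the same noise and initial state, coincide. The long-standing question of pathwise uniqueness for \eqref{sbm} was recently answered in the negative in \cite{SBM}.

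The standard models of population genetics and ecology violate (A) and (B). We replace these assumptions by
\begin{description}
\item[] (A$^*$) individuals move as Brownian particles, but their reproduction may depend on the rest of the population, on other species, and on the past,
\item[] (B$^*$) the variance of reproduction is continuous, and the net input of mass is locally bounded.
\end{description}
The corresponding equation is
\begin{equation}\label{eq}
\partial_tu=\tfrac12u''+\beta+\sqrt{\gamma u}\,\dot W,\qquad 0\le t\le T,\quad x\in\mathbb R.
\end{equation}
By a \emph{solution} we mean a triple of random fields $(u,\gamma,\beta)$ satisfying \eqref{eq} against smooth compactly supported test functions. Here $u$ and $\gamma$ are continuous, adapted and non-negative, while $\beta$ is predictable and almost surely bounded on compact sets. No relation between $(\gamma,\beta)$ and $u$ is imposed.

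Our main results, Theorems \ref{T1}, \ref{T2}, \ref{T3}, are stated and proved in Section \ref{sec:main}. They have the following consequences, in which $T>0$ and $\nu>0$ are arbitrary, and the initial states are deterministic and continuous.

\begin{corollary}\label{C1}
Let $b$ be bounded and measurable, and let $u_0:\mathbb R\to[0,1]$ be neither identically $0$ nor identically $1$. No $[0,1]$-valued solution of
\begin{equation}\label{wf}
\partial_tu=\tfrac12u''+b(u)+\sqrt{\nu u(1-u)}\,\dot W
\end{equation}
on $[0,T]$ is strong, and pathwise uniqueness fails whenever a solution exists.
\end{corollary}

Solutions exist for Lipschitz $b$ with $b(0)\ge0\ge b(1)$, see \cite{Sh88}, \cite{Sh94}. This includes the Wright--Fisher (stepping stone) equation, where $b=0$, and the stochastic Fisher--KPP equation \cite{MS}, where $b(u)=u(1-u)$.

\begin{corollary}\label{C2}
Consider the symbiotic branching system
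\[
\partial_tu=\tfrac12u''+\sqrt{\nu uv}\,\dot W_1,\qquad \partial_tv=\tfrac12v''+\sqrt{\nu uv}\,\dot W_2,
\]
with any constant correlation between $W_1$ and $W_2$. Suppose that $v_0>0$ on some compact interval, and that $u_0$ vanishes on a subinterval but not on the whole interval. Then no non-negative solution on $[0,T]$ is strong, and pathwise uniqueness fails whenever a solution exists.
\end{corollary}

Independent noises give the mutually catalytic model. For existence, see \cite{DP}, \cite{EF}.

\begin{corollary}\label{C3}
Let $b$ be measurable and locally bounded, and let $g\ge0$ be continuous with $g(x,0)>0$. If $u_0\not\equiv0$ vanishes on some interval, then no non-negative solution of
\[
\partial_tu=\tfrac12u''+b(u)+\sqrt{g(x,u)u}\,\dot W
\]
on $[0,T]$ is strong, and pathwise uniqueness fails whenever a solution exists.
\end{corollary}

In Corollaries \ref{C2} and \ref{C3}, the two solutions that we construct separate immediately, with probability one.

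Our terminology follows Sagitov's treatment \cite{Sa} of critical branching with overlapping generations. There, a non-Markov population is observed through counts with freely chosen individual scores. The log-Laplace transform of a count is put into a branching renewal equation, in which everything beyond the quadratic term acts as a free term or a small error. We use a similar equation in space, with the interactions as the error.

A suitable score detects \emph{islands}, that is, isolated colonies of width about $a$ and mass about $a^2$. Section \ref{sec:bre} shows that on average at least $a^{-2-\kappa}$ of them appear in unit time, where $\kappa>0$. The mass of an island behaves like $\xi$. Section \ref{sec:cb} shows that a small difference between two versions of $\xi$ is magnified by the factor $a^{-2}$ with probability nearly $a^2$. Since $\kappa>0$, a discrepancy between two solutions passes from each scale to the next larger one.

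The following remarks place the results in the literature and identify the borrowed ideas.
\begin{enumerate}
\item Pathwise uniqueness holds when the noise coefficient is H\"older continuous with exponent above $3/4$, see \cite{MP}, and see \cite{LXY1} for the exponent $3/4$. Counterexamples were found for signed solutions in \cite{MMP14}, and for non-negative solutions with immigration in \cite{BMP}, \cite{Ch}.
\item The closest earlier result is \cite{SBM}. Nonuniqueness for \eqref{sbm}, the case $g=1$, $b=0$ of Corollary \ref{C3}, is due to that paper. Our proof does not use its results. What is added here is the treatment of interacting populations, which have no branching property, no scale invariance, and possibly no uniqueness in law.
\item Weak existence and uniqueness in law for \eqref{wf} go back to \cite{Sh88}, and were extended to irregular drifts in \cite{BMS}, \cite{KT}. For the equations of Corollary \ref{C3}, see \cite{MW}, \cite{LXY2}. To our knowledge, pathwise uniqueness was open for \eqref{wf}, even with $b=0$, and for the mutually catalytic model.
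\item The spatial equation \eqref{bre} is classical \cite{Wat}. That small values of the solution of \eqref{sbm} are governed by a killed Ornstein--Uhlenbeck eigenvalue smaller than one was discovered in \cite{MMP17}, using the very singular solution of \cite{BPT}. Lemma \ref{Lscore} is an elementary version of this fact.
\item Testing a solution against a slightly perturbed noise is an idea of Tsirelson \cite{Ts} and Warren \cite{Wa}. The coupling in Section \ref{sec:main} is that of Yamada and Watanabe, see \cite{Ku}. The separation argument in Lemma \ref{Lunion} is of the kind used in \cite{Ya} and in arbitrage theory.
\item Theorem \ref{T1} concerns zeros at which $u$ is sufficiently flat. We leave open whether separation occurs near every boundary point of $\{u>0\}$ at which $\gamma>0$.
\end{enumerate}

\subsection*{Notational agreements}
\begin{enumerate}
\item We write $u_t=u(t,\cdot)$ and $\la f,g\ra=\int fg\,dx$. Functions given on an interval are extended by zero. The heat semigroup is $P_t$, with kernel $p_t$. Quadratic variations are denoted by $[M]$ and $[M,Z]$.
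\item Filtrations satisfy the usual conditions, $\inf\emptyset=\infty$, and bounds on $\beta$ are meant almost everywhere.
\item In Sections \ref{sec:pc}--\ref{sec:cb}, a number $\Lambda\ge2$ is fixed, and $a>0$ is sufficiently small in terms of $\Lambda$. We put
\[
R:=(\ln a)^2,\qquad I:=(-5R,5R).
\]
Thus $R^C=a^{o(1)}$, while $e^{-cR}$ is smaller than any fixed power of $a$.
\item In these sections, the positive constants $c,C$ depend on $\Lambda$ only, and may change from line to line.
\end{enumerate}

\section{Population counts for a pair of solutions}\label{sec:pc}

Given a non-negative score $f$, we call $\la u_t,f\ra$ a population count. We work with solutions in a box, about whose behaviour at the lateral boundary nothing is assumed.

\subsection{Correlated pairs and islands}

Let $z=(t_0,x_0)$ and $r>0$. On the event $\gamma(z)>0$, the fields
\begin{equation}\label{zoom}
(u^*,\gamma^*,\beta^*)(t,x):=\gamma(z)^{-1}\,(r^{-1}u,\ \gamma,\ r\beta)(t_0+r^2t,\ x_0+rx)
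\end{equation}
solve \eqref{eq} with the rescaled white noise, and $\gamma^*(0,0)=1$.

Fix $\rho\in[0,1)$. Let $W,W^\circ$ be independent white noises for a common filtration, and put $\tilde W:=\rho W+\sqrt{1-\rho^2}\,W^\circ$. For solutions $(u,\gamma,\beta)$ and $(\tilde u,\tilde\gamma,\tilde\beta)$ driven by $W$ and $\tilde W$, define
\begin{equation}\label{h}
w:=u/\gamma,\qquad \tilde w:=\tilde u/\tilde\gamma,\qquad h:=w+\tilde w-2\rho\sqrt{w\tilde w}\ \ge(1-\rho)w.
\end{equation}
The field $h$ measures the discrepancy between the solutions. When both solutions are rescaled by \eqref{zoom}, the space-time integrals of $w$ and $h$ are multiplied by exactly $r^{-4}$.

Fix any sequence of positive numbers such that
\begin{equation}\label{eta}
\eta_0\le a^{10},\qquad \tfrac12\eta_j\le\eta_{j+1}\le\eta_j,\qquad \eta_j\to0,
\end{equation}
and put $\delta_j:=a^{30}\eta_j\le a^{40}$.

\begin{definition}
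A pair of level $j$ consists of two solutions on $[0,R]\times\bar I$, driven by $W$ and $\tilde W$, and a stopping time $\zeta>0$. The test functions are supported in $I$, while the filtered space and the random initial states are arbitrary. We require $\gamma(0,0)=1$ and, at times before $\zeta$, that $\gamma>0$, $|\beta|\le\delta_j\gamma$, and
\[
\Big|\frac{\gamma(t,x)}{\gamma(s,y)}-1\Big|\le\delta_{j+k}\quad\text{whenever }|t-s|\le Ra^{2k},\ |x-y|\le5Ra^k,\ k\ge0.
\]
The same is required of $(\tilde\gamma,\tilde\beta)$.
\end{definition}

In particular, $|\gamma-1|\le\delta_j$ before $\zeta$. On the event $\zeta>t_0$, rescaling a sub-box by \eqref{zoom} with $r=a$ turns a pair of level $j$ into a pair of level $j+1$. The \emph{failure time} of a pair of level $j$ is
\[
\tau:=\zeta\wedge\inf\Big\{t\le R,\ t<\zeta:\ \int_0^t\!\!\int_Ih\ge\eta_j^2\ \text{ or }\ \int_0^t\!\!\int_Iw\ge a^{-8}\Big\}.
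\]

\begin{definition}
A function $f\ge0$ on $I$ is an island if
\[
X(f):=\int_{-R}^Rf\ge a,\qquad \int_If\le1,\qquad \int_{R\le|x|\le5R}f\le a^{20}.
\]
\end{definition}

The aim of Sections \ref{sec:pc}--\ref{sec:cb} is to prove the following statement for every $j\ge0$.
\begin{description}
\item[] (H$_j$) If $u_0$ is almost surely an island, then a pair of level $j$ satisfies $\rP(\tau\le R)\ge a^3\,\rE X(u_0)$.
\end{description}
The point is that this bound does not depend on $\rho$.

\subsection{Expected counts}

Fix a smooth $\chi:I\to[0,1]$ with compact support, equal to one on $[-\frac92R,\frac92R]$, with $|\chi'|,|\chi''|\le1$.

\begin{lemma}\label{Lmean}
Consider a pair and a stopping time $\sigma\le\zeta$. If $0\le f\le1$ is supported in $[-4R,4R]$ and $0<t\le R$, then
\[
\rE(\la u_t,f\ra;\sigma>t)\le\rE\la u_0,P_tf\ra+Ce^{-cR^2/t}\,\rE\int_0^{\sigma\wedge t}\la u_s,1\ra ds+a^{39}.
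\]
\end{lemma}

\begin{proof}
The non-negative process $\la u_s,\chi P_{t-s}f\ra$ has drift
\[
\la u_s,\chi'(P_{t-s}f)'+\tfrac12\chi''P_{t-s}f\ra+\la\beta_s,\chi P_{t-s}f\ra.
\]
The derivatives of $\chi$ vanish within distance $R/2$ of the support of $f$. Hence before $\zeta$ the drift is at most $Ce^{-cR^2/t}\la u_s,1\ra+20Ra^{40}$. Stop at $\sigma\wedge t$, localise, and apply Fatou's lemma.
\end{proof}

\subsection{Events in disjoint boxes}

A weak solution may use randomness shared by distant boxes, so we cannot assume any independence between them. The next lemma serves instead.

\begin{lemma}\label{Lunion}
Let $Q_1,\ldots,Q_N$ be disjoint space-time boxes with initial times $t_i$, and let $A_i$ be events. Let $\alpha_i\ge0$ be $\mathcal F_{t_i}$-measurable, with $\sum\alpha_i\le1$. Suppose that $\rP'(A_i)\ge\rE'\alpha_i$ for every $\rP'\ll\rP$ under which the restrictions of $W,W^\circ$ to $Q_i$ are independent $(\mathcal F_t)$-white noises. Then
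\[
\rP(A_1\cup\ldots\cup A_N)\ge\tfrac14\sum\nolimits_i\rE\alpha_i.
\]
\end{lemma}

\begin{proof}
Let $\mathcal K_i$ be the space of square integrable stochastic integrals over $Q_i$ with respect to $(W,W^\circ)$. We claim that $1_{A_i}-\alpha_i$ lies in the $L^1$-closure of the cone $\mathcal K_i+L^1_+$. Otherwise the Hahn--Banach theorem gives a bounded $q\ge0$, orthogonal to $\mathcal K_i$, with $\rE q=1$ and $\rE(q(1_{A_i}-\alpha_i))<0$. Under $\rP'=q\rP$, the integrals of deterministic functions over $Q_i$ are continuous martingales with unchanged covariations. By L\'evy's theorem the noises in $Q_i$ remain white and independent, which contradicts the assumption.

So for $\epsilon>0$ there is $Y^i\in\mathcal K_i$ with $\rE(\alpha_i+Y^i-1_{A_i})_+\le\epsilon$. Write $Y^i_t$ for the running integral, let $\sigma_i$ be the first $t\ge t_i$ with $\alpha_i+Y_t^i\notin(0,1)$, and put $N_i:=\alpha_i+Y^i_{\sigma_i}\in[0,1]$. For the event $H=\{\sigma_i<\infty,N_i=1\}$, optional stopping gives
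\[
\rP(H\setminus A_i)=\rE(\alpha_i+Y^i-1_{A_i};H)\le\epsilon.
\]
On $\{\sigma_i=\infty\}\setminus A_i$ we have $N_i=\alpha_i+Y^i-1_{A_i}$. Thus $\rE(N_i;A_i^c)\le2\epsilon$.

The variables $Y^i_{\sigma_i}$ are orthogonal, because the boxes are disjoint. Moreover, $\rE(Y^i_{\sigma_i})^2\le\rE N_i^2\le\rE N_i=\rE\alpha_i$. With $\mu:=\sum\rE\alpha_i$, this yields
\[
\rE\Big(\sum N_i\Big)^2\le2\rE\Big(\sum\alpha_i\Big)^2+2\mu\le4\mu.
\]
By the Cauchy--Schwarz inequality, $\mu-2N\epsilon\le(4\mu\,\rP(\bigcup A_i))^{1/2}$. Let $\epsilon\to0$.
\end{proof}

\section{The branching renewal equation in space}\label{sec:bre}

For a bounded score $f\ge0$, let $V_tf\ge0$ be the solution of
\begin{equation}\label{bre}
V_tf=P_tf-\frac12\int_0^tP_{t-s}(V_sf)^2ds,
\end{equation}
that is, of $\partial_tv=\frac12v''-\frac12v^2$ with $v_0=f$. By the comparison principle, $V_tf$ is monotone in $f$, and
\begin{equation}\label{apriori}
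V_tf\le\min(2/t,\ P_tf).
\end{equation}

\subsection{Stability under interaction}

\begin{lemma}\label{Llap}
Consider a pair and a stopping time $\sigma\le\zeta$ such that
\begin{equation}\label{mass}
\la u_0,1\ra\le e^{10R},\qquad\int_0^{\sigma\wedge1}\la u_s,1\ra ds\le e^{10R}.
\end{equation}
If $0\le f\le a^{-24}$ is supported in $[-3R,3R]$ and $t\le1$, then
\[
\big|\rE e^{-\la u_t,f\ra}-\rE e^{-\la u_0,V_tf\ra}\big|\le\rP(\sigma\le1)+a^{10}.
\]
\end{lemma}

\begin{proof}
Use \eqref{bre} together with $(V_sf)^2\le a^{-24}P_sf$ and $|p_s'|\le Cs^{-1/2}p_{2s}$. This shows that $V_sf$ and $(V_sf)'$ are $O(e^{-cR^2})$ for $|x|\ge\frac92R$, $s\le1$. Hence $v_s:=\chi V_{t-s}f$ satisfies $|\partial_sv+\frac12v''-\frac12v^2|\le Ce^{-cR^2}$. By It\^o's formula, the drift of $e^{-\la u_s,v_s\ra}$ equals
\[
e^{-\la u_s,v_s\ra}\Big(-\la u_s,\partial_sv+\tfrac12v''-\tfrac12v^2\ra-\la\beta_s,v_s\ra+\tfrac12\la u_s,(\gamma_s-1)v_s^2\ra\Big).
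\]
Since $xe^{-x}\le1$, before $\zeta$ its absolute value is at most $Ce^{-cR^2}\la u_s,1\ra+CRa^{16}$. Now stop at $\sigma\wedge t$ and use \eqref{mass}, which also allows us to replace $v_0$ by $V_tf$.
\end{proof}

\subsection{A score that detects islands}

Put
\[
F:=R\,1_I+a^{-21}1_{\{R\le|x|<5R\}},\qquad \phi_n:=V_n(F+1_{[-R,R]})-V_nF\ge0.
\]

\begin{lemma}\label{Lscore}
There are absolute constants $\kappa>0$ and $l_0\ge1$ such that, for $\frac14a^{-2}\le n\le\frac12a^{-2}$,
\begin{align}
&V_nf(x)\le Ca^2e^{-a|x|}\quad\text{whenever }0\le f\le a^{-22}1_I,\label{up}\\
&\int_{|x|\le l_0/a}\phi_n(x)dx\ge a^{2-2\kappa}.\label{low}
\end{align}
\end{lemma}

\begin{proof}
We first check two properties of the function
\[
G(y):=1.51\,(1+y^2/4)\,e^{-y^2/2}.
\]
With $z=y^2/4$, differentiation gives
\[
\frac{\frac12G^2-\frac12G''-\frac12yG'-G}{G}=\frac{1.51(1+z)^2e^{-2z}-\frac32+z}{2(1+z)}.
\]
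We have $e^{2z}-3z(1+z)\ge(1-z)^2(1+z)\ge0$. So the derivative $-2z(1+z)e^{-2z}$ of $(1+z)^2e^{-2z}$ is at least $-\frac23$, and $(1+z)^2e^{-2z}\ge1-\frac23z$. The ratio above is therefore positive, and it tends to $\frac12$ at infinity. Hence for some $c_0>0$,
\begin{equation}\label{G1}
\tfrac12G''+\tfrac12yG'+(1+c_0)G\le\tfrac12G^2.
\end{equation}
Next, for a standard normal $Y$ and $\psi(y)=1+y^2$,
\[
\rE\psi^2(Y)=6,\qquad\tfrac12\rE\psi'(Y)^2=2,\qquad \rE(G\psi^2)(Y)=1.51\cdot\frac{119}{32\sqrt2}<3.98.
\]
After a smooth truncation, we get a bounded $\psi\ge0$, supported in some $[-l_0,l_0]$, with
\begin{equation}\label{G2}
\lambda:=\rE\big(\tfrac12\psi'^2+G\psi^2\big)(Y)\big/\rE\psi^2(Y)<1.
\end{equation}

Proof of \eqref{up}. Put $\bar v_s(x):=s^{-1}G(x/\sqrt s)$. Apply the first bound in \eqref{apriori} for $|x|\le10R$ and the second for $|x|>10R$. This gives $V_1f\le Ce^{-x^2/(2R^2)}\le CR^2\bar v_{R^2}$. Define $s_1$ by $(s_1/R^2)^{c_0}=CR^2$, so that $s_1$ is at most a fixed power of $R$. By \eqref{G1}, $(s_1/s)^{c_0}\bar v_s$ is a supersolution for $s\le s_1$, and $\bar v_s$ is a supersolution for all $s$. Therefore
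\begin{equation}\label{super}
V_{s-R^2+1}f\le\bar v_s,\qquad s\ge s_1.
\end{equation}
Taking $s=n+R^2-1\in[\frac14a^{-2},a^{-2}]$, we obtain \eqref{up}.

Proof of \eqref{low}. Put $v_s:=V_s(F+1_{[-R,R]})$. The function $\phi$ solves the heat equation with killing rate $\frac12(v_s+V_sF)\le v_s$. The Feynman--Kac formula and the reversibility of Brownian motion $B$ give
\[
\int_{|x|\le l_0/a}\phi_n\ \ge\int_{-1}^1\rE_y\Big(e^{-\int_0^nv_s(B_s)ds};\ |B_n|\le l_0/a\Big)dy.
\]
Require $|B_s|\le2$ for $s\le1$, an event of probability at least $c$. On it, \eqref{apriori} gives $v_s(B_s)\le\min(2/s,R+2)$ for all $s$. So the killing up to time $s_1-R^2+1$ costs a factor no smaller than $R^{-C}$.

The process $Y_r:=B_{s_1e^r-R^2+1}/\sqrt{s_1e^r}$ is an Ornstein--Uhlenbeck process with generator $\frac12\partial^2-\frac12y\partial$. Given $B_1\in[-2,2]$, the density of $Y_0$ on $[-l_0,l_0]$ is at least half the standard normal density. By \eqref{super}, the remaining killing is dominated by killing $Y$ at rate $G$ for a time $r\le2\ln(1/a)$. Also $|Y_r|\le l_0$ implies $|B_n|\le l_0/a$.

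The killed semigroup $T_r$ is symmetric for the Gaussian scalar product $(\cdot,\cdot)$. By the spectral theorem, Jensen's inequality and \eqref{G2},
\[
(1_{[-l_0,l_0]},T_r1_{[-l_0,l_0]})\ge c(\psi,T_r\psi)\ge ce^{-\lambda r}\ge ca^{2\lambda}.
\]
The integral in \eqref{low} is thus at least $R^{-C}a^{2\lambda}$, and we may take $\kappa:=(1-\lambda)/2$.
\end{proof}

\subsection{Discrepancies created by small islands}

\begin{proposition}\label{Pmany}
Assume {\rm(H$_{j+1}$)}. Consider a pair of level $j$ such that, for some $l\in[1,R]$, almost surely
\begin{equation}\label{start}
m_0:=1\wedge\int_{-l}^lu_0\ \ge a,\qquad\int_Iu_0(x)e^{-(|x|-l)_+}dx\le\Lambda m_0.
\end{equation}
Put $\pi:=a^3\rE m_0$. If a stopping time $\sigma\le\zeta$ satisfies \eqref{mass} and $\rP(\sigma\le1)\le\pi$, then
\[
\rP\Big(\sigma>1,\ \int_0^1\!\!\int_{-3R}^{3R}h\ge a^4\eta_{j+1}^2\Big)\ge a^{-2-\kappa}\pi.
\]
\end{proposition}

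\begin{proof}
For a shift $\vartheta\in[0,10Ra)$, let $z_i=(t_i,x_i)$ run over the points with
\[
t_i\in(\tfrac14+Ra^2\mathbb Z)\cap[\tfrac14,\tfrac12],\qquad x_i\in(\vartheta+10Ra\mathbb Z)\cap[-l-l_0,l+l_0].
\]
There are at most $a^{-3}$ such points. The boxes $Q_i:=(t_i,t_i+Ra^2]\times(x_i+aI)$ are disjoint and lie in the region $t\le1$, $|x|\le l+l_0+1\le3R$.

Put $\hat u_i(x):=a^{-1}u(t_i,x_i+ax)$ for $x\in I$. Let $E_i$ be the event that $\zeta>t_i$ and $\hat u_i/\gamma(z_i)$ is an island. Put $X_i:=X(\hat u_i/\gamma(z_i))$ on $E_i$, and $X_i:=0$ otherwise. On $\{\sigma>1\}$ we have $\frac12\le\gamma(z_i)\le2$. Considering the three ways in which $E_i$ can then fail, we find
\begin{equation}\label{detect}
e^{-\la\hat u_i,F\ra}\big(1-e^{-X(\hat u_i)}\big)\le2X_i+4a\big(1-e^{-X(\hat u_i)/(2a)}\big)+e^{-R/2}+1_{\{\sigma\le1\}}.
\end{equation}

Observe that $\la\hat u_i,f\ra=\la u_{t_i},f_i\ra$ for $f_i(y):=a^{-2}f((y-x_i)/a)$, and that
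\[
V_{t_i}f_i(y)=a^{-2}V_{n_i}f((y-x_i)/a),\qquad n_i:=t_i/a^2.
\]
For the three scores $F$, $F+1_{[-R,R]}$ and $(2a)^{-1}1_{[-R,R]}$ occurring in \eqref{detect}, relations \eqref{up} and \eqref{start} give $\la u_0,V_{t_i}f_i\ra\le Cm_0$. Take expectations in \eqref{detect} and apply Lemma \ref{Llap}. Since $\rE m_0\ge a$, we get
\[
\rE X_i\ge c\,\rE\int u_0(y)\,a^{-2}\phi_{n_i}((y-x_i)/a)\,dy-Ca\,\rE m_0.
\]
For a fixed $t_i$ and $|y|\le l$, relation \eqref{low} shows that the average over $\vartheta$ of $\sum_{x_i}a^{-2}\phi_{n_i}((y-x_i)/a)$ is at least $a^{-2\kappa}/(10R)$. There are at least $1/(4Ra^2)$ values of $t_i$. Hence $\vartheta$ can be chosen so that
\begin{equation}\label{count}
\sum\nolimits_i\rE X_i\ge(cR^{-2}a^{-2-2\kappa}-Ca^{-2})\,\rE m_0\ge8a^{-2-\kappa}\,\rE m_0.
\end{equation}

Let $A_i\subset E_i$ be the event that the pair rescaled at $z_i$ with $r=a$ has failure time at most $R$. Take any $\rP'$ as in Lemma \ref{Lunion} with $\rP'(E_i)>0$. Almost sure properties, and stochastic integrals over $Q_i$, are the same under $\rP'$ as under $\rP$. So under $\rP'(\cdot\,|\,E_i)$ the rescaled pair is of level $j+1$ and starts from an island, and (H$_{j+1}$) gives $\rP'(A_i)\ge a^3\rE'X_i$. This also holds trivially if $\rP'(E_i)=0$. Lemma \ref{Lunion} with $\alpha_i=a^3X_i$ and \eqref{count} now yield
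\[
\rP\Big(\bigcup\nolimits_iA_i\Big)\ge2a^{-2-\kappa}\pi.
\]
On $A_i\cap\{\sigma>1\}$, either $\iint_{Q_i}h\ge a^4\eta_{j+1}^2$ or $\iint_{Q_i}w\ge a^{-4}$. By Lemma \ref{Lmean} and \eqref{start},
\[
\rE\Big(\int_0^1\!\!\int_{|x|\le l+l_0+1}w;\ \sigma>1\Big)\le C.
\]
So the second alternative occurs for some $i$ with probability at most $Ca^4\le C\pi$. Subtracting this and $\rP(\sigma\le1)$ completes the proof.
\end{proof}

\section{Perturbations of the continuous state branching process}\label{sec:cb}

An infinitesimal difference $Z$ between two coupled versions of $\xi$ is a local martingale with $d[\xi,Z]=\frac12Z\,dt$. Since $d[\xi]=\xi\,dt$, this forces $d[Z]\ge Z^2(4\xi)^{-1}dt$, so $Z$ is very volatile when $\xi$ is nearly extinct. We now make this quantitative. Put
\[
\theta:=\min(\tfrac1{40},\tfrac\kappa4),\qquad p:=1+\theta.
\]

\subsection{A Lyapunov function}

\begin{lemma}\label{Llyap}
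There are $x_*>0$ and a decreasing function $\Gamma:[0,\infty)\to(0,1]$, with bounded continuous first and second derivatives, such that
\begin{equation}\label{lyap}
\frac x2\Gamma''+\Big(\frac p2+x\Big)\Gamma'+\Big(\frac{p\theta}{8(x\vee x_*)}-1\Big)\Gamma\ge0,\qquad x\ge0.
\end{equation}
\end{lemma}

\begin{proof}
Take $\Gamma(x):=\exp\{-\theta(1+Ax)^\theta-8x\}$, and write
\[
y:=-x\Gamma'/\Gamma=y_1+8x,\qquad y_1=\theta^2Ax(1+Ax)^{\theta-1}.
\]
Here $xy_1'=y_1\frac{1+\theta Ax}{1+Ax}\le\theta y_1+\theta^2$, so that $xy'\le\theta y+\theta^2+8x$. With $x$ in place of $x\vee x_*$, the left side of \eqref{lyap} multiplied by $2x/\Gamma$ equals
\[
y^2-xy'-\theta y-2xy+\tfrac14p\theta-2x\ \ge\ \tfrac12y^2+\tfrac18\theta-10x.
\]
We used $2xy\le y^2/4$, $2\theta y\le y^2/4+4\theta^2$ and $5\theta^2\le\theta/8$. The right side is non-negative for $x\le\theta/80$, and also for $x\ge1$ because $y\ge8x$. It is non-negative in between if $A$ is so large that the increasing function $y_1$ exceeds $5$ at $\theta/80$.

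Finally, on $[0,1]$ the function $\Gamma$ is bounded away from zero and its derivatives are bounded. Hence \eqref{lyap} holds for $x\le x_*$ as well, if $x_*$ is small.
\end{proof}

\subsection{Magnification of small differences}

\begin{lemma}\label{Lamp}
Let $a^4\le\pi\le a^3$, and let $\tau$ be a stopping time with $\rP(\tau\le R)\le\pi$. Let $M\ge0$ and $Z$ be It\^o processes on $[0,\tau\wedge R]$ with $M_0\le1$ and $[Z]\le1$. Suppose that the drifts of $M$ and $Z$, and the differences
\[
\frac{d[M]}{dt}-M,\qquad\frac{d[M,Z]}{dt}-\frac Z2,
\]
are bounded in absolute value by a process $\epsilon_t$ with $\rE\int_0^{\tau\wedge R}\epsilon_tdt\le\pi^2$. Then
\[
\rP\big(\tau>1,\ [Z]_1\ge a^4/64\big)\le a^{-2-3\theta}\pi.
\]
\end{lemma}

\begin{proof}
Put $m:=a^2/R$. We first show that
\begin{equation}\label{sup}
\rP\Big(\tau>1,\ \sup_{t\le1}|Z_t|\ge m\Big)\le CR^3m^{-p}\pi.
\end{equation}
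Dividing $Z$ by $1\vee|Z_0|$ preserves the assumptions and this event, so for \eqref{sup} we may assume $|Z_0|\le1$. Define
\[
\tau':=\tau\wedge(R-\pi)\wedge\inf\{t:|Z_t|\ge R\},\qquad x_t:=\frac{M_t}{R-t},\qquad\Phi_t:=|Z_t|^p(R-t)\Gamma(x_t).
\]
Let $N_t:=(R-t)(x_t\vee x_*)\ge M_t$ and $k_t:=Z_t/(2N_t)$. From $d[Z]-2k\,d[M,Z]+k^2d[M]\ge0$ we get
\[
\frac{d[Z]}{dt}\ge\frac{Z^2}{4N}-(2|k|+k^2)\epsilon.
\]
It\^o's formula applies to $|Z|^p$, since $|z|^p$ has an absolutely continuous derivative. Its second order term is $\frac12p\theta|Z|^{\theta-1}1_{\{Z\ne0\}}d[Z]$. By the product rule, the drift of $\Phi$ is at least $|Z|^p$ times the left side of \eqref{lyap} at $x_t$, minus an error of at most
\[
C\Big((R-t)|Z|^\theta+|Z|^\theta+|Z|^p+\frac{|Z|^p}{R-t}\Big)\epsilon_t.
\]
Up to $\tau'$, the process $\Phi$ is thus bounded and has drift at least $-CR^2\pi^{-1}\epsilon_t$.

Since $[Z]\le1$, the exponential martingale inequality gives
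\[
\rP(\tau'<R-\pi)\le\pi+\pi^2+2e^{-(R-2)^2/2}\le3\pi.
\]
Consequently, for every stopping time $\sigma$,
\[
\rE\Phi_{\sigma\wedge\tau'}\le\rE\Phi_{\tau'}+CR^2\pi\le R^p(\pi+3R\pi)+CR^2\pi\le CR^3\pi.
\]
Take for $\sigma$ the first time at which $|Z|\ge m$. On the event in \eqref{sup} we have $\Phi_{\sigma\wedge\tau'}\ge\Gamma(2)m^p$, unless $M$ reaches $R$ by time $1$. If $\int\epsilon\le1$, the latter requires the martingale part of $M$ to reach $R-2$ with quadratic variation at most $R+1$. So this exception has probability at most $\pi^2+e^{-cR}$, and \eqref{sup} follows.

Next, $\rP(\int\epsilon>m)\le\pi^2/m\le\pi$. If $\sup_{t\le1}|Z_t|<m$ and $\int\epsilon\le m$, then the martingale part of $Z$ stays in $[-3m,3m]$ up to time $1$. It is a time-changed Brownian motion, so it accumulates quadratic variation $a^4/64=R^2m^2/64$ in this interval with probability at most $Ce^{-cR^2}$. Adding the three bounds proves the lemma.
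\end{proof}

\subsection{Basic separation result}

\begin{proposition}\label{Pbasic}
For every $\rho\in[0,1)$ and every sequence \eqref{eta}, statement {\rm(H$_j$)} holds for all $j\ge0$.
\end{proposition}

\begin{proof}
We prove (H$_j$) directly for large $j$, and then descend according to the chart
\[
(\mathrm H_j)\ \longleftarrow\
\begin{cases}
\text{lower bound \eqref{lower}}\ \longleftarrow\ \text{Proposition \ref{Pmany}}\ \longleftarrow\ (\mathrm H_{j+1}),\\
\text{upper bound \eqref{upper}}\ \longleftarrow\ \text{Lemma \ref{Lamp}}.
\end{cases}
\]
Suppose that a pair of level $j$ starts from an island, and that
\[
\rP(\tau\le R)<\pi:=a^3\rE X(u_0)\in[a^4,a^3].
\]
Then \eqref{mass} holds with $\sigma=\tau$, and \eqref{start} holds with $l=R$ and $m_0=X(u_0)$. Write $\eta=\eta_j$ and $\delta=\delta_j$.

\emph{Large $j$.} Let $\eta^2\le(1-\rho)a^4$ and $f:=1_{[-3R,3R]}$. For $t\le1$ we have $V_tf\ge e^{-1/2}P_tf\ge\frac12$ on $[-R,R]$. Lemma \ref{Llap} therefore gives $\rE(1-e^{-\la u_t,f\ra})\ge\frac14\rE X(u_0)-2\pi$. On the other hand, \eqref{h} shows that $\int_0^1\la u_t,f\ra dt\le2a^4$ on $\{\tau>1\}$. Integrating over $t$, we get $a/4\le3\pi+2a^4$, which is false.

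\emph{Lower bound.} Now assume (H$_{j+1}$). Since $\eta_{j+1}\ge\eta/2$, Proposition \ref{Pmany} gives
\begin{equation}\label{lower}
\rP(A)\ge a^{-2-\kappa}\pi,\qquad A:=\Big\{\tau>1,\ \int_0^1\!\!\int_{-3R}^{3R}h\ge\tfrac14a^4\eta^2\Big\}.
\end{equation}

\emph{Upper bound.} Take a smooth $\psi$ with $1_{[-3R,3R]}\le\psi\le1_{[-4R,4R]}$ and $|\psi''|\le1$. Put $J:=\{3R\le|x|\le4R\}$ and
\[
D:=\tilde u-u,\qquad M_t:=\la u_t,\psi\ra,\qquad Z_t:=\la D_t,\psi\ra/(2\eta).
\]
With respect to $(W,W^\circ)$, the noise coefficients of $u$ and $\tilde u$ are the vectors
\[
S=\gamma\sqrt w\,(1,0),\qquad\tilde S=\tilde\gamma\sqrt{\tilde w}\,\big(\rho,\sqrt{1-\rho^2}\big).
\]
Let $\hat h:=|\tilde S-S|^2$, so that $d[Z]/dt=\la\hat h,\psi^2\ra/(4\eta^2)$. In the norm of $L^2([0,\tau\wedge R]\times I)$ we have $\|\sqrt h\|\le\eta$ and $\|\sqrt w\|\le a^{-4}$, whence $\|\sqrt{\tilde w}\|\le2a^{-4}$. By the triangle inequality in $\mathbb R^2$,
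\[
\big\|\sqrt{\hat h}-\sqrt h\big\|\le\delta\big(\|\sqrt w\|+\|\sqrt{\tilde w}\|\big)\le3a^{26}\eta.
\]
It follows that $[Z]\le1$ up to $\tau\wedge R$, and that $[Z]_1\ge a^4/64$ on $A$.

Put $e:=\hat h+\delta(w+\tilde w)$. Its integral over $[0,\tau\wedge R]\times I$ is at most $Ca^{10}\eta$. The identity
\[
2S\cdot(\tilde S-S)=\tilde\gamma\tilde u-\gamma u-\hat h=D+O(e)
\]
shows that $|D|\le C\big(\sqrt{u\hat h}+e\big)$, and that $d[M,Z]/dt=\la D+O(e),\psi^2\ra/(4\eta)$. Also $d[M]/dt=\la\gamma u,\psi^2\ra$. Both $\psi''$ and $\psi-\psi^2$ vanish outside $J$. Hence the four quantities in Lemma \ref{Lamp} are bounded by
\[
\epsilon_t:=C\int_Ju_t+\frac C\eta\Big(\int_J\sqrt{u_t\hat h_t}+\int_Ie_t+R\delta\Big).
\]
Since $u_0$ is an island, Lemma \ref{Lmean} gives $\rE\int_0^{\tau\wedge R}\!\int_Ju\le2Ra^{20}$. By the Cauchy--Schwarz inequality, $\rE\int_0^{\tau\wedge R}\epsilon_tdt\le C\sqrt R\,a^{10}\le\pi^2$. Lemma \ref{Lamp} now yields
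\begin{equation}\label{upper}
\rP(A)\le a^{-2-3\theta}\pi.
\end{equation}
As $3\theta<\kappa$, this contradicts \eqref{lower}.
\end{proof}

\section{Main results}\label{sec:main}

\subsection{Separation theorems}

Consider a solution of \eqref{eq}. Let $\mathbf W$ be a finite family of independent white noises for its filtration, one of which is $W$. Let $U$ be a continuous adapted process with values in a Polish space. Its components are $u$, $\gamma$, the primitive $\int_0^t\!\int_0^x\beta$, and any further unknowns of the model.

Let $K(\mathbf W,\cdot)$ be the conditional law of $U$ given $\mathbf W$. A \emph{replica} $\tilde U$ is obtained by sampling $U$ and $\tilde U$ independently from $K(\mathbf W,\cdot)$. As recalled in Section \ref{sec:T1}, these are two solutions on one filtered space with the same noise. If the solution is strong, they coincide.

\begin{definition}
A point $(t,x)$ is a flat zero if
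\[
\int_{x-1}^{x+1}u(t,y)|y-x|^{-5/2}dy<\infty.
\]
A time $t$ is mixed for an interval $J$ if $\{t\}\times J$ contains both a flat zero and a point where $u>0$. A compact rectangle $[T_1,T_2]\times J\subset(0,T)\times\mathbb R$ is mixed if $\gamma>0$ on it and infinitely many $t\in[T_1,T_2]$ are mixed for $J$.
\end{definition}

For example, every interior point of an interval on which $u_t$ vanishes is a flat zero.

\begin{theorem}\label{T1}
Consider any solution of \eqref{eq} and its replica. Almost surely, $(u,\gamma)$ and $(\tilde u,\tilde\gamma)$ differ in every neighbourhood of every mixed rectangle.
\end{theorem}

\begin{theorem}\label{T2}
Let $u_0$ and $\gamma_0$ be deterministic. Suppose that $\gamma_0>0$ on a compact interval $J$, and that $u_0$ vanishes on a subinterval of $J$ but not on all of $J$. Then almost surely $(u,\gamma)$ and $(\tilde u,\tilde\gamma)$ differ on $[0,t]\times\mathbb R$ for every $t>0$.
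\end{theorem}

\begin{theorem}\label{T3}
Suppose that $0\le u\le1$, $\gamma=\nu(1-u)$, and $|\beta|$ is bounded by a constant. If $u_0$ is deterministic and takes a value in $(0,1)$, then $\rP(u\ne\tilde u)>0$.
\end{theorem}

Corollary \ref{C1} follows from Theorem \ref{T3}. Corollary \ref{C2} follows from Theorem \ref{T2} with $\gamma=\nu v$, taking for $\mathbf W$ independent noises that generate $(W_1,W_2)$. For Corollary \ref{C3}, apply Theorem \ref{T2} with $\gamma=g(x,u)$, taking for $J$ a small neighbourhood of a finite endpoint of a maximal interval on which $u_0$ vanishes.

\subsection{Finding a starting configuration}\label{sec:find}

Fix rational times $0<T_0<T_1<T_2<T_3<T$ and compact intervals $J\subset J'\subset J''$ with rational endpoints, each in the interior of the next. Put $O:=[T_0,T_3]\times J''$. Fix also $C_0\ge1$ and a modulus of continuity $\omega$. Let $\zeta(U)$ be the infimum of those $t\in[T_0,T_3]$ for which one of the conditions
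\begin{equation}\label{reg}
u\le C_0,\qquad|\beta|\le C_0,\qquad C_0^{-1}\le\gamma\le C_0,\qquad\gamma\text{ has modulus }\omega
\end{equation}
fails on $[T_0,t]\times J''$. In this subsection constants may depend on these data, but not on $r$.

Let $\sh(y):=1/\cosh y$. Take a smooth $0\le\chi_0\le1$, supported in $J''$ and equal to one near $J'$, and consider the counts
\[
Y_r(t,x):=r^{-2}\int\chi_0(y)u(t,y)\,\sh\Big(\frac{y-x}r\Big)dy.
\]
Put $L:=128C_0$. Call a triple $(t,x,r)$ with $x\in J'$ \emph{good} if
\[
Y_r(t,x)<5L,\qquad r^{-2}\int_{x-6r}^{x+6r}u(t,y)dy>L.
\]

\begin{lemma}\label{Lgood}
Almost surely on $\{\zeta(U)=\infty\}$, the following holds. If $t\in[T_1,T_2]$ is mixed for $J$ and $\epsilon>0$, there is a rational good triple $(t',x,r)$ with $|t'-t|<\epsilon$ and $r<\epsilon$.
\end{lemma}

\begin{proof}
Fix a rational point $(t_0,x_0)\in(T_0,T_3)\times J$ and an integer $n$. For small $r$, put
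\[
S_r:=\inf\{t\ge t_0:\ u(t,y)>0\text{ and }Y_r(t,y)<L\text{ for some }y\in J'\}.
\]
Follow a line $x(t)=x_0+k(t-t_0)$, with $|k|\le n$, as long as it stays in $J$ and $t\le T_3$. Put $Y_t:=Y_r(t,x(t))$. Since $\sh(y)\sh(y'-y)\le2\sh(y')$, before $S_r$ we have
\begin{equation}\label{far}
\sh\Big(\frac{y-x(t)}r\Big)\le\frac{2Y_t}L\quad\text{for all }y\in J'\text{ with }u(t,y)>0.
\end{equation}
Measure time in units of $r^2$, and recall that $\sh''=\sh-2\sh^3$ and $|\sh'|\le\sh$. Points outside $J'$ contribute only $O(e^{-c/r})$ to the dynamics of $Y$. Hence before $S_r\wedge\zeta(U)$, and while $r^{1/4}\le Y\le2$, relation \eqref{far} shows that the drift of $Y$ is at least
\[
\tfrac12\big(1-2(4/L)^2\big)Y-nrY-Cr\ge Y/5.
\]
Likewise, the quadratic variation of $Y$ grows at rate at most $3C_0Y^2/L$.

Let $f$ be a smooth non-increasing function equal to $Y^{-16}$ on $(0,1]$ and to zero on $[2,\infty)$. For $r^{1/4}\le Y\le1$, the drift of $f(Y)$ is at most $(-\frac{16}5+408C_0/L)Y^{-16}\le0$. For $Y\ge1$ it is at most $C$. The available time is $O(r^{-2})$. So the probability that $Y_{t_0}\ge2$ and $Y$ reaches $r^{1/4}$ before $S_r\wedge\zeta(U)$ is at most $Cr^{-2}r^4$.

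Summing over the slopes $k\in r\mathbb Z\cap[-n,n]$ gives $O(r)$. By the Borel--Cantelli lemma, almost surely none of these events occurs for small dyadic $r$. This holds simultaneously for all $(t_0,x_0,n)$.

Now let $t$ be mixed, with a flat zero $(t,x)$, $x\in J$. By continuity, choose $(t_0,x_0)$ with $u(t_0,x_0)>0$ and $0<t-t_0<\epsilon\wedge1$. Then $Y_r(t_0,x_0)\to\infty$ as $r\to0$, whereas $Y_r(t,x)=O(r^{1/2})$. For large $n$, one of our lines stays in $J$ and passes within distance $r$ of $x$ at time $t$. Therefore $S_r\le t$ for small dyadic $r$. We thus find $|t'-t|<\epsilon$, $y\in J'$ and $r<\epsilon$ with $u(t',y)>0$ and $Y_r(t',y)<L$.

At this point $(t',y)$, the function $s\mapsto s^2Y_s$ is continuous and non-decreasing, and $Y_s\to\infty$ as $s\to0$. Let $s$ be the largest number below $r$ with $Y_s=4L$. Then $2s<r$, and so $Y_{2s}\le4L$. Since $\sh(z)\le2e^{-|z|/2}\sh(z/2)$, points at distance more than $6s$ from $y$ contribute at most $8e^{-3}Y_{2s}<2L$ to $Y_s$. Hence $(t',y,s)$ is good. Goodness is an open condition, so the triple can be made rational.
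\end{proof}

\subsection{Proof of Theorem \ref{T1}}\label{sec:T1}

It suffices to treat one pair of rational rectangles $[T_1,T_2]\times J\subset O$ as above. By choosing $C_0$ and $\omega$, we can make $\rP(\gamma>0\text{ on }O,\ \zeta(U)<\infty)$ arbitrarily small. Let $\mathcal E$ be the event that $\zeta(U)=\infty$ and $[T_1,T_2]\times J$ is mixed. It is then enough to prove
\begin{equation}\label{goal}
\rP\big(\mathcal E,\ \zeta(\tilde U)=\infty,\ (u,\gamma)=(\tilde u,\tilde\gamma)\text{ on }O\big)=0.
\end{equation}

\emph{Step 1: coupling.} For $\rho\in[0,1]$, take an independent copy $\mathbf W^\circ$ of $\mathbf W$, and put $\tilde{\mathbf W}:=\rho\mathbf W+\sqrt{1-\rho^2}\,\mathbf W^\circ$. Given the noises, sample $U$ from $K(\mathbf W,\cdot)$ and $\tilde U$ from $K(\tilde{\mathbf W},\cdot)$ independently. Call the resulting law $\rP_\rho$. The replica corresponds to $\rho=1$.

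The $K$-law of $U$ up to time $t$ depends only on the noise up to time $t$. Hence $\mathbf W$ and $\mathbf W^\circ$ are white noises for the joint filtration, and $U,\tilde U$ are solutions driven by $\mathbf W,\tilde{\mathbf W}$. For Borel sets $H_1,H_2$,
\begin{equation}\label{ou}
\rP_\rho(U\in H_1,\tilde U\in H_2)=\rE\big(K(\mathbf W,H_1)K(\tilde{\mathbf W},H_2)\big)\to\rP_1(U\in H_1,\tilde U\in H_2),\quad\rho\to1,
\end{equation}
by the strong continuity of the Ornstein--Uhlenbeck semigroup on $L^2$. Put $\zeta:=\zeta(U)\wedge\zeta(\tilde U)$.

\emph{Step 2: one trial.} Put $\Lambda:=5e^6LC_0$, and fix $a$ sufficiently small for this $\Lambda$. For $r_0>0$ define
\[
\eta_k:=a^{-30}\max_{0\le i\le k}2^{i-k}\big(C_0\,\omega(6Rr_0a^i)+C_0^2r_0a^i\big).
\]
If $r_0$ is small, this sequence satisfies \eqref{eta}. Consider triples $(t,x,r)$ with $t\in[T_1-r_0,T_2+r_0]$, $x\in J'$ and $r\le r_0$. We take $r_0$ so small that the boxes $[t,t+Rr^2]\times(x+r\bar I)$ lie in $O$, with $\chi_0=1$ on them.

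Let $\rho<1$. Condition $\rP_\rho$ on any $\mathcal F_t$-event on which $\zeta>t$ and the triple is good. By \eqref{reg}, the rescaling \eqref{zoom} produces a pair of level $0$. It satisfies \eqref{start} with $l=6$ and $m_0=1$, so that $\pi=a^3$.

In rescaled time, the drift of $Y_r(\cdot,x)$ before $\zeta$ is at most $\frac12Y_r+1$, provided $r_0$ is small. Gronwall's lemma gives
\[
\rE\int_0^{1\wedge\zeta^*}\!\!\int_Iu^*\le Ce^{5R},
\]
where $\zeta^*$ is the rescaled $\zeta$ and $C$ depends only on $C_0$. Let $\sigma$ be the minimum of $\zeta^*$ and the time at which the running integral of $u^*$ reaches $e^{10R}$. Then $\rP(\sigma\le1)\le\rP(\zeta^*\le1)+a^3/2$. So either $\rP(\zeta^*\le1)\ge a^3/2$, or Propositions \ref{Pbasic} and \ref{Pmany} apply. In both cases the event
\begin{equation}\label{success}
\zeta\le t+r^2\quad\text{or}\quad\int_t^{t+r^2}\!\!\int_{J''}h\ge r^4a^4\eta_1^2
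\end{equation}
has probability at least $a^3/2$. The conditioning event was arbitrary. Hence the same bound holds for the conditional probability given $\mathcal F_t$, whenever $\zeta>t$ and the triple is good.

\emph{Step 3: many trials.} Fix $n$. On $\mathcal E$ there are infinitely many mixed times. By Lemma \ref{Lgood}, there are $\Delta>0$ and a finite deterministic set $\mathcal T$ of triples as in Step 2, all with $r^2\le\Delta$, that have the following property. On $\mathcal E$, outside an event of probability $1/n$, the set $\mathcal T$ contains $n$ good triples whose times are more than $\Delta$ apart. The choice depends only on the law of $U$, and not on $\rho$.

Select good triples from $\mathcal T$ in order of time, skipping those within time $\Delta$ of the last one selected. This procedure is adapted, and on the event just described it selects at least $n$ triples. Each event \eqref{success} is decided before the next selection. With $\epsilon_n:=a^4\eta_1^2\min_{\mathcal T}r^4$, we obtain for all $\rho<1$
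\begin{equation}\label{trials}
\rP_\rho\Big(\mathcal E,\ \zeta(\tilde U)=\infty,\ \iint_Oh<\epsilon_n\Big)\le\frac1n+(1-a^3/2)^n.
\end{equation}

\emph{Step 4: removing the perturbation.} On $\{\zeta=\infty\}$ we have $h\le(\sqrt w-\sqrt{\tilde w})^2+2(1-\rho)C_0^2$. Partition $C(O)^2$ into countably many Borel sets of small diameter. If the diameter is small enough and $\rho$ is close to one, then $\iint_Oh<\epsilon_n$ whenever $\zeta=\infty$ and $(u,\gamma)$, $(\tilde u,\tilde\gamma)$ fall into the same set.

The event that $\mathcal E$ occurs, $\zeta(\tilde U)=\infty$, and both fall into the same set is a countable disjoint union of product events. By \eqref{ou} and Fatou's lemma, its $\rP_1$-probability is bounded by the right side of \eqref{trials}. It contains the event in \eqref{goal}, and letting $n\to\infty$ finishes the proof.\qed

\subsection{Proofs of Theorems \ref{T2} and \ref{T3}}

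We produce flat zeros from a supersolution of the branching renewal equation with a singular score. Let $x_0$ be an interior point of a compact interval $J$. Take a smooth $0\le\chi_1\le1$, equal to one near $x_0$ and supported in $J\cap[x_0-1,x_0+1]$. Let $\zeta$ be a stopping time before which the first three conditions in \eqref{reg} hold on $J$. For $t\le1\wedge T$ and $\varepsilon\in(0,1)$, put
\[
v_s(x):=A\chi_1(x)\big(t-s+\varepsilon+(x-x_0)^2\big)^{-5/4},\qquad0\le s\le t.
\]
Write $q$ for the expression in brackets. Near $x_0$ we have $\partial_sv+\frac12v''\le CAq^{-9/4}$, while $v^2=A^2q^{-5/2}$ and $q\le3$. Away from $x_0$ the derivatives of $v$ are bounded. So for large $A$, uniformly in $t$ and $\varepsilon$,
\[
\partial_sv+\tfrac12v''\le\tfrac12\gamma v^2+C\quad\text{before }\zeta,\qquad\int_0^t\!\!\int v\le Ct^{1/4}.
\]
Let $\mathcal L$ be the exponential martingale of $-\iint v\sqrt{\gamma u}\,dW$, stopped at $\zeta$. Equation \eqref{eq} gives
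\begin{equation}\label{dens}
\mathcal L_t\le\exp\big\{\la u_0,v_0\ra+Ct^{1/4}-\la u_{t\wedge\zeta},v_{t\wedge\zeta}\ra\big\}.
\end{equation}
Define the probability measure $\rQ_\varepsilon:=\mathcal L_t\rP$. As $\varepsilon\to0$, we have $\la u_t,v_t\ra\to\infty$ unless $(t,x_0)$ is a flat zero. Therefore
\begin{equation}\label{flat}
\rP\big((t,x_0)\text{ is a flat zero},\ \zeta>t\big)\ge\exp\big\{-At^{-5/4}\la u_0,\chi_1\ra-Ct^{1/4}\big\}\inf_\varepsilon\rQ_\varepsilon(\zeta>t).
\end{equation}

\begin{proof}[Proof of Theorem \ref{T2}]
Choose $x_0$ and $\chi_1$ with $\la u_0,\chi_1\ra=0$. Let $\zeta$ be the infimum of the times $t$ for which one of the three bounds fails on $[0,t]\times J$. By \eqref{dens}, $\rQ_\varepsilon(\zeta\le t)\le e^{Ct^{1/4}}\rP(\zeta\le t)$. Moreover, $\rP(\zeta>0)\to1$ as $C_0\to\infty$. So \eqref{flat} shows that $(t,x_0)$ is a flat zero with probability tending to one as $t\to0$.

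By Fubini's theorem, almost surely these times $t$ have positive measure in every interval $(0,\epsilon)$. By continuity, for small $t$ we also have $\gamma_t>0$ on $J$ and $u_t\not\equiv0$ on $J$. Hence every $(0,\epsilon)\times J$ contains a mixed rectangle, and Theorem \ref{T1} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Choose $J$ and $\epsilon>0$ with $2\epsilon\le u_0\le1-2\epsilon$ on $J$. Choose $\chi_1$ so that some $x_1\in J$ lies outside its support. Let $\zeta$ be the first time $s$ at which $\max_Ju_s\ge1-\epsilon$ or $u(s,x_1)\le\epsilon$. Since $u$ and $\beta$ are bounded, $u$ satisfies the mild form of \eqref{eq}. By Girsanov's theorem, under $\rQ_\varepsilon$ this reads
\[
u(s,x)=P_su_0(x)+O(s)+N(s,x)-\int_0^{s\wedge\zeta}\!\!\int p_{s-r}(x-y)(v\gamma u)(r,y)\,dy\,dr,\qquad s\le t.
\]
Here $N$ is a stochastic convolution against a $\rQ_\varepsilon$-white noise, with integrand bounded by $\sqrt\nu$. By the Burkholder inequality and Kolmogorov's criterion, $\sup_{[0,t]\times J}|N|\to0$ in $\rQ_\varepsilon$-probability as $t\to0$, uniformly in $\varepsilon$. The last integral is non-negative, and at $x=x_1$ it is at most $Ct^{1/4}$. Thus $\rQ_\varepsilon(\zeta>t)\ge\frac12$ for all small $t$.

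By \eqref{flat} and Fubini's theorem, with positive probability $(t,x_0)$ is a flat zero for a set of times $t<\zeta\wedge T$ of positive measure. Before $\zeta$ we have $\gamma>0$ on $J$ and $u(t,x_1)>0$. So a mixed rectangle exists with positive probability. Since $\gamma$ is a function of $u$, Theorem \ref{T1} completes the proof.
\end{proof}

\end{document}
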